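\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}\def\ZZ{{\mathbb Z}}\def\SS{{\mathbb S}}\def\LL{{\mathbb L}}\def\KK{{\mathbb K}}
\def\fA{{\mathfrak A}}\def\E{{\mathcal E}}\def\F{{\mathcal F}}\def\H{{\mathcal H}}\def\M{{\mathcal M}}\def\N{{\mathcal N}}\def\T{{\mathcal T}}
\def\sA{{\mathsf A}}\def\sB{{\mathsf B}}\def\sC{{\mathsf C}}\def\sD{{\mathsf D}}\def\sL{{\mathsf L}}\def\sW{{\mathsf W}}
\def\sb{{\mathsf b}}\def\sc{{\mathsf c}}
\def\g{\gamma}\def\e{\epsilon}\def\th{\theta}\def\z{\zeta}\def\Om{\Omega}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\sh}{sh}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}
\newcommand{\tout}{\mathrm{out}}\newcommand{\tin}{\mathrm{in}}\newcommand{\sol}{\mathrm{s}}
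\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Bound states and asymptotic completeness\\ in the sine-Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every attractive coupling of the sine-Gordon model we construct a Haag--Kastler net from the six-vertex model, using only bounded operators. We show that the spectrum consists of breathers and solitons with the predicted masses, and that every state without solitons is a scattering state of breathers.

At the reflectionless couplings we also construct the solitons and prove asymptotic completeness at all energies. The S-matrix is that of Zamolodchikov, including its poles of higher order.
\end{abstract}

\section{Introduction}

A bound state is easy to put into an S-matrix and hard to put into a quantum field theory. If a factorizing S-matrix has no pole in the physical strip, one can write down fields localized in wedges and, under regularity assumptions, obtain local observables from them \cite{Lechner08,AL17}. If it has poles, the fields must be corrected by a bound state operator \cite{CT15,CT17,Cadamuro19}, whose one-particle component has the form $M_{\overline f}\Delta^{\frac12}$. The deficiency indices of this operator depend on the zeros of $f$ \cite{Tanimoto15}, and in \cite{Tanimoto16} the self-adjointness needed for locality was established up to two particles. The goal behind these papers is a Haag--Kastler net which has a prescribed S-matrix with poles, and in which every state is a scattering state.

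The standard example is the sine-Gordon model with $\beta^2<4\pi$. Put $p=\beta^2/(8\pi-\beta^2)\in(0,1)$. It is predicted \cite{DHN75,KT77,ZZ79} that the particles are a soliton and an antisoliton of mass $M$, and breathers with masses and amplitudes
\begin{equation}\label{eq:pred}
 m_k=2M\sin\frac{k\pi p}2\quad(1\le k<1/p),\qquad
 S_{kl}=f_{k+l}\,f_{|k-l|}\prod_{j=1}^{\min(k,l)-1}f_{|k-l|+2j}^2,
\end{equation}
where $f_j(\th)=\frac{\sinh\th+i\sin(j\pi p/2)}{\sinh\th-i\sin(j\pi p/2)}$. At the reflectionless couplings $p=1/N$ the solitons also scatter diagonally, and one obtains the minimal S-matrix of type $D_{N+1}$ \cite{KM90}. The Euclidean constructions \cite{FS76,GP26} concern the model with an additional mass term. The form factor program (see \cite{KS26}) takes the particle content and its completeness as input.

In this paper we derive both. For every $p\in(0,1)$ we construct a net with observables in all double cones. Its spectrum is built from the particles above, and the breather scattering states span the whole subspace without solitons, in particular all states of mass below $2M$. For $p=1/N$ the scattering states of breathers, solitons and antisolitons span the entire Hilbert space. The precise statement is Theorem \ref{th:main}. For other $p$ we do not construct soliton scattering states. We also do not compare the net with a functional integral: the name of the model refers to its lattice regularization and its S-matrix.

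We avoid the bound state operator altogether. The wedge algebra is generated by a half-infinite six-vertex chain, and the transfer matrices become unitaries which map it into itself. Their joint spectrum consists of finite Blaschke products, as in \cite[Section 3.2]{Tanimoto15}, and the zeros are the particles. Positivity confines the zeros to finitely many horizontal lines. At the edge of positivity a representation of the Yang--Baxter algebra becomes reducible, and its pieces give isometries which create particles. Their range projections add up to $1$, and this identity yields asymptotic completeness.

Several ideas are borrowed. The six-vertex regularization is due to Destri and de Vega \cite{DdV87}. That the corner transfer matrix is a lattice boost was observed by Tetel'man and Thacker \cite{Thacker86}. Our vertex operators are an operator-algebraic version of those in \cite{JM95,Lukyanov95}, and their fusion into the current which creates the lightest breather appears in \cite{JS98}. Wedge endomorphisms given by inner functions come from \cite{LW11}, and their use as a second lightlike translation from \cite{BT15}. The scattering theory adapts \cite{BBS01,Duell18}.

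This paper is organized as follows. Section \ref{prelim} collects the algebraic input. In Sections \ref{vacuum} and \ref{vertex} we construct the vacuum and the vertex operators. In Section \ref{spectrum} we compute the spectrum and obtain the net. Particles are created in Section \ref{creating}, and completeness and the S-matrix are treated in Section \ref{scattering}. Section \ref{summary} assembles the results.

\section{Preliminaries}\label{prelim}
\subsection{Borchers triples}
Let $W_R=\{x:x_1>|x_0|\}$. A {\bf Borchers triple} $(\M,U,\Om)$ consists of a von Neumann algebra, a positive energy representation of the Poincar\'e group, and an invariant cyclic and separating vector, such that $\Ad U(g)\M\subset\M$ whenever $gW_R\subset W_R$. Assign the translates of $\M$ and $\M'$ to right and left wedges, and their intersections to double cones. This gives a local covariant net. We call it a Haag--Kastler net if $\Om$ is cyclic for every double cone.

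We write the modular operator as $\Delta=e^{-2\pi K}$, the modular conjugation as $J$, and $\alpha_\th=\Ad e^{i\th K}$. We use two standard facts \cite[Chapter VIII]{Takesaki}. If $x,x'\in\M$ and $x'\Om=e^{-yK}x\Om$ with $y>0$, then $\alpha_\th(x)$ extends to a bounded, $*$-strongly continuous function on $\RR+i[0,y]$, analytic inside, with $\alpha_{iy}(x)=x'$. Also, the entire analytic elements $A$ are dense and satisfy $A\Om\in\M'\Om$. We put $\SS=\RR+i(0,\pi)$.

\subsection{The six-vertex matrix and its modules}
Fix $0<p<1$ and put $\g=\pi p$, $\nu=\frac1{1+p}$, $\sh\th=\sinh\nu\th$. Thus $\sh(\th+i\pi+i\g)=-\sh\th$. Let $e_\pm$ be the basis of $\CC^2$, $e_{ij}$ the matrix units and $\bar i=-i$. The matrix $R(\th)$ fixes $e_i\otimes e_i$, and
\[
 R(\th)e_i\otimes e_{\bar i}=\sb(\th)e_i\otimes e_{\bar i}+\sc(\th)e_{\bar i}\otimes e_i,\qquad
 \sb(\th)=\frac{\sh\th}{\sh(\th+i\g)},\quad \sc(\th)=\frac{\sh i\g}{\sh(\th+i\g)}.
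\]
It satisfies the Yang--Baxter equation. Its product $\check R$ with the flip satisfies $\check R(0)=1$ and $\check R(\th)^{-1}=\check R(-\th)=\check R(\bar\th)^*$. In $|\im\th|<\pi$ its only pole is $-i\g$. As $\re\th\to\pm\infty$, we have $\sc\to0$ and $\sb\to e^{\mp i\nu\g}$ exponentially fast. With the antiautomorphism $\tilde a=\sigma^xa^t\sigma^x$ applied to the first factor, we have the crossing relation
\begin{equation}\label{eq:Rcross}
 R(\th+i\pi)=\sb(-\th)^{-1}\,(R(\th)^{-1})^\sim .
\end{equation}

A {\bf module} is a finite-dimensional space, graded by a spin $S^z$, with an operator matrix $\T(\eta)=\left(\begin{smallmatrix}\sA&\sB\\ \sC&\sD\end{smallmatrix}\right)$ which conserves the total spin and satisfies
\begin{equation}\label{eq:RTT}
 R_{00'}(\eta-\eta')\T_0(\eta)\T_{0'}(\eta')=\T_{0'}(\eta')\T_0(\eta)R_{00'}(\eta-\eta').
\end{equation}
The tensor product $X\otimes X'$ carries the matrix $\T'\T$. For a sequence $Z=(\z_1,\dots,\z_n)$, the space $\E_Z=(\CC^2)^{\otimes n}$ with $\T_Z(\eta)=R_{0n}(\eta-\z_n)\cdots R_{01}(\eta-\z_1)$ is a module. The operator $\check R_{j,j+1}(\z_j-\z_{j+1})$ intertwines it with the module in which $\z_j,\z_{j+1}$ are interchanged. Products give intertwiners $\check R_w:\E_Z\to\E_{wZ}$ for all permutations $w$.

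Suppose that the $\z_j$ are imaginary and that $\bar Z$ is the reversed sequence. The intertwiner $G_Z:\E_Z\to\E_{\bar Z}$ of the reversal is a hermitian matrix, if it is finite. Its range $X_Z$ is a module. Since $\T_Z(\eta)^*=\T_{\bar Z}(\eta)^{-1}$ for real $\eta$, the nondegenerate form $\<G_Zv,G_Zv'\>:=\<v,G_Zv'\>$ on $X_Z$ is invariant, that is, it makes $\T_{\bar Z}(\eta)$ unitary. We call $Z$ a {\bf line} if moreover $|\z_j|<\frac\pi2$, $G_Z\ge0$ and $X_Z$ is irreducible.

For $k\ge0$ let $W_k(\z)$ be the module with basis $v_0,\dots,v_k$ and matrix $\sL_k(\eta-\z)$, where
\[
 \sL_k(\eta)=\begin{pmatrix}\sh(\eta+i\g(\frac12+S^z))&\sh(i\g)S^-\\ \sh(i\g)S^+&\sh(\eta+i\g(\frac12-S^z))\end{pmatrix}.
\]
Here $S^zv_m=(\frac k2-m)v_m$, $S^+v_m=\sqrt{[m][k+1-m]}\,v_{m-1}$, $S^-=(S^+)^t$ and $[m]=\frac{\sin m\nu\g}{\sin\nu\g}$. If $(k-1)\g<\pi$, the coefficients of $S^+$ are positive. Then $W_k$ is irreducible and $\sL_k(\eta)$ is a multiple of a unitary for real $\eta$. We use two standard fusion rules \cite{KRS81,KR87,CP91}.
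\begin{itemize}
 \item[(F1)] Let $\Sigma_k=(i\g\frac{k-1}2,i\g\frac{k-3}2,\dots,-i\g\frac{k-1}2)$ with $(k-1)\g<\pi$. Then $X_{\Sigma_k}$ is the space of symmetric tensors, and its matrix is equivalent to $\sL_k(\eta)/\sh(\eta+i\g\frac{k+1}2)$.
 \item[(F2)] $W_k(-\frac{i\g}2)\otimes W_k(\frac{i\g}2)$ has the same composition factors as the direct sum of $W_{k+1}(0)\otimes W_{k-1}(0)$ and the one-dimensional module $\sh(\eta-i\g\frac k2)\sh(\eta+i\g\frac{k+2}2)\cdot1$.
\end{itemize}
Rule (F2) is usually stated for generic $e^{i\nu\g}$. It is an identity between traces of words in $\sA,\sB,\sC,\sD,S^z$, so it holds for all values by continuity.

\begin{lemma}\label{lm:irr}
Let $k,l\ge1$ and $(k-1)\g,(l-1)\g<\pi$. Then $W_k(\z)\otimes W_l(\z')$ is irreducible unless $\z-\z'\equiv\pm i\g m$ modulo $i(\pi+\g)$ for some $m\in\{\frac{|k-l|}2+1,\dots,\frac{k+l}2\}$.
\end{lemma}
\begin{proof}
Let $v=\sum_mc_mv_m\otimes v_{j-m}$, $j\ge1$, be annihilated by all $\sC(\eta)$. The component of $\sC(\eta)v$ along $v_m\otimes v_{j-1-m}$ is a combination of $c_m$ and $c_{m+1}$. The coefficients are nonzero multiples of $\sh(\eta-\z+i\g(\frac{k+1}2-m))$ and $\sh(\eta-\z'+i\g(j-m-\frac{l+1}2))$. These functions are independent unless $\z-\z'\equiv i\g(\frac{k+l}2+1-j)$. If $j>\min(k,l)$, one equation has a single term, and all $c_m$ vanish recursively. Hence $v=0$ outside the listed cases.

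As $\sC$ raises the spin, every nonzero submodule then contains $v_0\otimes v_0$. The same argument for the transposes of $\sB(\eta)$ shows that the annihilator of a proper submodule contains the dual basis vector. So there is no nonzero proper submodule.
\end{proof}

\begin{lemma}\label{lm:lines}
Let $(k-1)\g<\pi$. Then $\Sigma_k$ is a line. If $0<2y<\g$ and $2y+(k-1)\g<\pi$, then $Z_{k,y}=(\Sigma_k+iy,\Sigma_k-iy)$ is a line, whose module is $W_k(-iy)\otimes W_k(iy)$ up to a scalar factor.
\end{lemma}
\begin{proof}
An irreducible module has at most one invariant hermitian form normalized on its vector of highest spin. With (F1) this proves the first claim. The intertwiner which exchanges the two halves of $Z_{k,y}$ is finite and invertible, so the module is as stated. It is irreducible by Lemma \ref{lm:irr}, also at $y=0$. Its normalized form is the unique solution of a linear system, hence continuous in $y\ge0$. It is nondegenerate throughout and positive at $y=0$, so it is positive.
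\end{proof}

\section{Constructing the vacuum}\label{vacuum}
\subsection{The half-chain algebra}
For a real sequence $Y$ and $a\in\End\E_Y$ we introduce a symbol $a_Y$. We identify it with $(a\otimes1)_{(Y,Y')}$ and with $(\check R_wa\check R_w^*)_{wY}$. This is consistent, because $\check R_w=1$ when $wY=Y$. Let $\fA$ be the $C^*$-completion. It carries commuting endomorphisms and a one-parameter group,
\[
 \rho_\eta(a_Y)=(1\otimes a)_{(\eta,Y)},\qquad \alpha_\th(a_Y)=a_{Y+\th}.
\]
We write $\rho_Y=\prod_{\eta\in Y}\rho_\eta$, so that $\fA=\End\E_Y\otimes\rho_Y(\fA)$. Rotations about the $z$-axis act on $\fA$, and we call their fixed points neutral.

Exchanging the blocks of $(Y,Y')$ shows that $\|a_Y-a_{Y'}\|\le C_n\|a\|\max_j|\eta_j-\eta_j'|$ for sequences of length $n$. The limits of $R$ at infinity are diagonal, and therefore
\begin{equation}\label{eq:neutral}
 \|\rho_\eta(a_Y)-a_Y\|=O(e^{-\nu|\eta|})\qquad\text{for neutral }a.
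\end{equation}

\begin{lemma}\label{lm:homog}
The elements $a_{(0,\dots,0)}$ are dense in $\fA$. On them $\alpha$ has the generator $i[\sum_{j\ge1}jh_{j,j+1},\cdot\,]$, where $h=-i\check R'(0)$ is the energy density of the XXZ chain.
\end{lemma}
\begin{proof}
Let $\mathfrak B$ be their closed span, and $d$ the supremum of $\operatorname{dist}(a_\th,\mathfrak B)$ over the unit ball of $\End\CC^2$. Exchanging $\th$ and $0$ gives $a_\th=a_0+\sum_{ij}b^{ij}_0\rho_0((e_{ij})_\th)$ with $\|b^{ij}\|\le C|\th|$. Hence $d\le4C|\th|d$, and $d=0$ for small $\th$. Then $\rho_\th(a_{(0,\dots,0)})$ lies in the algebra of $(0,\dots,0,\th)$, hence in $\mathfrak B$. So $\alpha_\th$ preserves $\mathfrak B$ for small, hence all, $\th$. It follows that every $\rho_\eta=\alpha_\eta\rho_0\alpha_{-\eta}$ preserves $\mathfrak B$, and $\mathfrak B=\fA$.

The intertwiner which exchanges $(\th,\dots,\th)$ and $(0,\dots,0)$, both of length $n$, is $1+i\th\sum_j\min(j,2n-j)h_{j,j+1}+O(\th^2)$. This gives the generator.
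\end{proof}

\subsection{Vacuum states}
Extend $\sim$ by $(a^1\otimes\dots\otimes a^n)^\sim=\tilde a^n\otimes\dots\otimes\tilde a^1$, and let $Y^{\rm op}$ be the reversed sequence. We call a state $\omega$ on $\fA$ a {\bf vacuum} if, for all $a_Y$ and $B\in\fA$, the function $F(\th)=\omega(Ba_{Y+\th})$ extends to a bounded continuous function on $\overline\SS$, analytic in $\SS$, with
\begin{equation}\label{eq:vac}
 F(\th+i\pi)=\omega\big(\rho_{Y+\th}(B)\,\tilde a_{Y^{\rm op}+\th}\big).
\end{equation}

\begin{proposition}
The vacua form a nonempty compact convex set.
\end{proposition}
\begin{proof}
Compactness follows from the maximum principle, since the boundary values are equicontinuous in $\th$.

For existence, take a sequence which starts with $0$ and contains every rational number infinitely often. Let $Y_L$ be its first $L$ terms, $L$ even. Let $\psi_L$ and $\Lambda_L$ be the vector and eigenvalue of Lemma \ref{lm:bethe}, and let $\omega$ be a limit point of the vector states. For $a\in\End\CC^2$ put
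\[
 M_L(a,\z)=\Tr_0\big(a_0\T_{Y_L}(\z)\big)/\Lambda_L(\z),
\]
where $0$ denotes the auxiliary space. By \eqref{eq:Rcross}, $M_L(a,\bar\z+i\pi)=M_L(\tilde a^*,\z)^*$. By Lemma \ref{lm:bethe}, $M_L$ is therefore bounded and analytic on $\overline\SS$. For real $\th$ the matrix $\T_{Y_L}(\th)$ is unitary and $|\Lambda_L(\th)|\ge1-|\sb(\th)|$. So $\|M_L(a,\z)\|\le C\|a\|e^{2|\re\z|}$ on the boundary, uniformly in $L$. The same holds inside, by the Phragm\'en--Lindel\"of principle.

Let $B=b_Z$ with $Z$ rational, let $\eta$ be rational, and let $\th$ be real with $|\th-\eta|\le\delta$. For large $L$ reorder $Y_L$ as $(\eta,Z,Y')$. Let $T$ be the unitary $\T_{(Z,Y')}(\th)$, with the first tensor factor as its auxiliary space. Since $R(\th-\eta)$ is the flip up to $O(\delta)$, we have, uniformly in $L$,
\[
 \Tr_0(a_0\T_{Y_L}(\th))=a_\eta T+O(\delta),\qquad TB=\rho_\eta(B)T+O(\delta).
\]
Taking $a=1$ gives $T\psi_L=\Lambda_L(\th)\psi_L+O(\delta)$. Hence $M_L(a,\th)B\psi_L=a_\eta\rho_\eta(B)\psi_L+O(\delta)$.

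Now consider $F_L(\th)=\<\psi_L,B\,M_L(a^1,\eta_1+\th)\cdots M_L(a^n,\eta_n+\th)\psi_L\>$. By iterating the last estimate, $F_L$ converges along the chosen subsequence to $F$ on $\RR$, and to the right-hand side of \eqref{eq:vac} on $\RR+i\pi$, locally uniformly. With the exponential bound, $F_L$ converges in $\overline\SS$ and the limit is bounded. General $B$ follow by density.
\end{proof}

Fix an extreme vacuum $\omega$, with GNS vector $\Om$. Let $\N=\fA''$, and let $\M_0$ be the weak closure of the neutral elements. Taking $a=1$ in \eqref{eq:vac} gives $\omega\rho_\eta=\omega$. So $V(\eta)A\Om=\rho_\eta(A)\Om$ defines commuting isometries. We write $V_Y=\prod_{\eta\in Y}V(\eta)$.

\begin{proposition}\label{pr:modular}
$\Om$ is separating for $\N$, with modular group $\alpha$. The $V(\eta)$ are unitary, and
\begin{equation}\label{eq:J}
 JV(\eta)J=V(\eta)^*,\qquad Ja_\eta^*J=V(\eta)^*\tilde a_\eta V(\eta).
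\end{equation}
The state $\omega$ is rotation invariant, $\N$ is a factor, and $\M_0$ is a type {\rm III} factor.
\end{proposition}
\begin{proof}
By complex conjugation, $\omega(a_{Y+\th}B)$ extends to $-\pi\le\im\th\le0$, with lower boundary value $\omega(\tilde a_{Y^{\rm op}+\th}\,\rho_{Y+\th}(B))$. This equals \eqref{eq:vac}, as the two operators commute. Gluing the two strips gives the KMS condition at $2\pi$.

Now \eqref{eq:vac} reads $Ja_Y^*\Om=V_Y^*\tilde a_{Y^{\rm op}}\Om$. Hence $\|a^*\Om\|\le\|\tilde a\Om\|$, and replacing $a$ by $\tilde a^*$ gives equality. So $\tilde a_{Y^{\rm op}}\Om$ lies in the range of $V_Y$. As $Y$ can be enlarged to contain $\eta$, $V(\eta)$ is unitary. Both relations \eqref{eq:J} follow from the same formula.

Let $u=\exp(i\sum_jf_j\sigma_j^z)$ on the chain of Lemma \ref{lm:homog}, with $f$ finitely supported. We follow \cite{FP81}. The vector $\Delta^{\frac12}u\Om=Ju^*J\Om$ induces the state $\omega$ on $\N$, and $-\log x\ge2(1-\sqrt x)$. Hence
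\[
 \|u\Om-\Delta^{\frac12}u\Om\|^2+\|u^*\Om-\Delta^{\frac12}u^*\Om\|^2
 \le2\pi\sum_jj\,\omega(u^*h_{j,j+1}u+uh_{j,j+1}u^*-2h_{j,j+1}).
\]
The right-hand side is $O(\sum_jj(f_{j+1}-f_j)^2)$. This can be made arbitrarily small while $f$ equals a given constant on a given initial segment. So every rotation is a pointwise limit on $\fA$ of automorphisms $\Ad u$ with $\|\omega\circ\Ad u-\omega\|\to0$. It follows that $\omega(q\,\cdot)$ is rotation invariant for each central $q\in\N$. Thus $\omega$ is invariant and the center of $\N$ lies in $\M_0$.

Let $A\in\M_0$ be fixed by $\alpha$. Then $\|(V(\eta)-1)A\Om\|$ is independent of $\eta$, and it vanishes by \eqref{eq:neutral}. So $A$ is fixed by all $\rho_\eta$. A projection $q$ fixed by all $\rho_\eta$ is central in $\N$, and $\omega(q\,\cdot)$ again satisfies \eqref{eq:vac}. By extremality $q\in\{0,1\}$. Hence the centralizer of $\omega$ in $\M_0$ is trivial, and both algebras are factors. As $\M_0\ne\CC1$, it cannot be semifinite.
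\end{proof}

\section{Vertex operators}\label{vertex}
\subsection{Elementary vertex operators}
Choose an isometry $\iota\in\M_0$ with $\iota\iota^*=(e_{++})_0$. Then $\iota^*\rho_0(\cdot)\iota$ is an automorphism of $\N$. It commutes with the rotation by $\pi$. Let $\F$ be the crossed product of $\N$ by these two automorphisms, as an action of $\ZZ\times\ZZ_2$, with implementing unitaries $\upsilon$ and $g$.

We represent $\F$ on the GNS space $\widehat\H$ of the dual state, and keep the symbols $\Om,J,\alpha$. They restrict to the previous objects. Put
\[
 \Phi_i=(e_{i+})_0\,\iota\,\upsilon,\qquad\Phi_i(\eta)=\alpha_\eta(\Phi_i).
\]
For each $\eta$ these are two isometries with $\Phi_i(\eta)\Phi_j(\eta)^*=(e_{ij})_\eta$, $\Phi_i(\eta)A=\rho_\eta(A)\Phi_i(\eta)$ for $A\in\N$, and $g\Phi_\pm=\pm\Phi_\pm g$. We extend $\rho_\eta$ to $\F$ as $\sum_i\Phi_i(\eta)\cdot\Phi_i(\eta)^*$, and we extend $V(\eta)$ accordingly.

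The algebra $\F$ is graded by $\ZZ^2\times\ZZ_2$. The generators $\Phi_+,\Phi_-,g$ have the degrees $(1,0;0)$, $(0,1;0)$, $(0,0;1)$, and the part of degree zero is $\M_0$. As $\M_0$ is of type III, each degree contains a unitary. We regard $\Phi(\eta)$ as a unitary $\CC^2\otimes\widehat\H\to\widehat\H$. Similarly, $\Phi(Y)=\Phi(\eta_1)\cdots\Phi(\eta_n)$ is a map $\E_Y\otimes\widehat\H\to\widehat\H$.

\begin{lemma}\label{lm:vertex}
\begin{enumerate}
 \item[(a)] $V(\eta)$ is unitary on $\widehat\H$. The $\Phi_i(\eta)$ and $V(\eta)$ extend to bounded analytic functions on $\SS$, continuous on $\overline\SS$, and $V(\z)=\sum_i\Phi_i(\z)J\Phi_i(\bar\z+i\pi)J$.
 \item[(b)] There is a unitary $z$ of degree $(1,1;0)$, commuting with $\N$ and all $\Phi_i(\eta)$, such that $\Phi_{\bar i}(\eta+i\pi)=z\Phi_i(\eta)^*$. On each degree, $V(\eta+i\pi)=\pm V(\eta)^*$.
 \item[(c)] There is a function $r$, analytic and zero-free in $|\im\th|<\pi$ and unimodular on $\RR$, such that
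 \begin{equation}\label{eq:exch}
  \Phi(\z,\z')=r(\z-\z')\,\Phi(\z',\z)\check R(\z-\z'),\qquad r(\th)r(\th+i\pi)=\sb(-\th).
 \end{equation}
 In closed substrips, $r$ tends to unimodular limits exponentially fast as $\re\th\to\pm\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
By covariance take $\eta=0$, and omit it.

(a) A homogeneous $x\in\F$ is $\rho(u)\cdot\rho(u)^*x$, with $u$ unitary and $\rho(u)^*x\in\M_0$. So the unitarity of $V$ extends from $\overline{\N\Om}$ to $\widehat\H$. The operator $\Phi_i^*V$ commutes with $\F$, and $J\Phi_i^*VJ\Om=\Delta^{\frac12}\Phi_i\Om$. Hence $\Phi_i(i\pi)=J\Phi_i^*VJ$, which gives (a).

(b) Put $\Phi_i'=\Phi_{\bar i}(i\pi)^*=JV^*\Phi_{\bar i}J$. For $A\in\N$ we have $V^*JAJV=J\rho(A)J$, since both sides lie in $\F'$ and agree on $\Om$. With \eqref{eq:J}, the isometries $\Phi_i'$ satisfy $\Phi_i'\Phi_j'^*=e_{ij}$ and $\Phi'_iA=\rho(A)\Phi'_i$. So $z=\Phi_+'^*\Phi_+$ is a unitary commuting with $\N$, and $\Phi_{\bar i}(i\pi)=z\Phi_i^*$.

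The element $\rho(z)z^*\in\M_0$ commutes with $\N$, so $\rho(z)=\lambda z$. Thus $\Ad z$ is a scalar on each degree. It preserves the state, so $z$ is fixed by $\alpha$. From (a) we get $V(i\pi)=zV^*JzJ$, hence $V(i\pi)Vx\Om=\lambda zxz^*\Om$ for $x\in\F$. Taking $x=1$ gives $\lambda=1$. Finally $zg=-gz$.

(c) For real arguments, $\Phi(\eta,\eta')^*\Phi(\eta',\eta)\check R(\eta-\eta')$ commutes with $\End\E\otimes\N$ and has degree zero. So it is a scalar, and this defines $r$ on $\RR$, with $r(\th)r(-\th)=1$. The identity
\[
 \Phi_+(0)^*\Phi_+(\th)\Phi_+(0)=r(\th)\Phi_+(\th)
\]
continues $r$ to $\overline\SS$ with $|r|\le1$, because $\Phi_+(\th)\Om\ne0$. Reflection continues it meromorphically to the lower strip, and the exchange relation persists. As $\Phi(0)$ is unitary, $\|\Phi(\th,0)\|=\|\Phi(\th)\|=\|\Phi(0,\th)\|$. Hence $|r(\th)|\ge\|\check R(\th)\|^{-1}$ in $\SS$. So $r$ and $1/r$ are bounded in closed substrips.

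For real $\th$, the exchange relation gives $\Phi_-(\th)^*\Phi_+(0)=r(-\th)\sb(-\th)\Phi_+(0)\Phi_-(\th)^*$. By (b), its continuation to $\th+i\pi$ gives the same identity with the factor $r(\th+i\pi)$. This is the second equation in \eqref{eq:exch}. It shows that the bounded function $f=r'/r$ has exponentially decaying $f(x+\frac{i\pi}2)+f(x-\frac{i\pi}2)$. Cauchy's formula
\[
 f(\th)=\frac1{2\pi}\int\frac{f(x+\frac{i\pi}2)+f(x-\frac{i\pi}2)}{\cosh(x-\th)}\,dx
\]
gives exponential decay on $\RR$, and hence in closed substrips.
\end{proof}

By \eqref{eq:exch} the $V(\eta)$ commute on $\widehat\H$. So the $V(\z)$, $\z\in\SS$, are commuting normal contractions. They have a joint spectral measure on the compact space $\mathcal S$ of analytic functions $t:\SS\to\CC$ bounded by $1$, such that $V(\z)$ is multiplication by $t(\z)$. Almost every $t$ is inner, and satisfies $t(\eta+i\pi)=\pm\overline{t(\eta)}$.

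\subsection{Lines}
\begin{proposition}\label{pr:line}
Almost every $t$ continues meromorphically to $\CC$. For each line $Z$ there is a unitary $\Psi_Z:X_Z\otimes\widehat\H\to\widehat\H$, with components in $\F$ of the same degrees as those of $\Phi(\bar Z)$, such that the following hold.
\begin{enumerate}
 \item[(a)] The function $\prod_{\z\in Z}t(u+\z)$ has no pole for $u\in\SS$. Its value at $u=0$ defines a unitary $V_Z$, which implements $\rho_Z=\Psi_Z(1\otimes\cdot)\Psi_Z^*$.
 \item[(b)] For real $\eta\neq0$, and with the flip understood, $\Phi(\eta)\Psi_Z=\Psi_Z\Phi(\eta)\LL_Z(\eta)$, where
 \[
  \LL_Z(\eta)=\prod_{\z\in Z}r(\eta-\z)\cdot\T_{\bar Z}(\eta)|_{X_Z}.
 \]
 The same holds with $\Phi(\eta)$ replaced by $\alpha_\eta(\Psi_{Z'})$ for another line $Z'$. The exchange matrix is then the restriction of the product of the $\LL_Z(\eta+\z)$, $\z\in\bar Z'$.
\end{enumerate}
\end{proposition}
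\begin{proof}
For $u$ near $\RR+\frac{i\pi}2$, all points of $Z+u$ lie in $\SS$, and $\Phi(Z+u)=\kappa\,\Phi(\bar Z+u)G_Z$ with a constant $\kappa\ne0$. Write $G_Z=\sum_a|w_a\>\<w_a|$, where the $w_a$ form a homogeneous orthonormal basis of $X_Z$. Put $x_a(u)=\Phi(\bar Z+u)w_a$. By Lemma \ref{lm:vertex}(a),
\begin{equation}\label{eq:VZ}
 \prod_{\z\in Z}V(u+\z)=\kappa\sum_ax_a(u)Jx_a(\bar u+i\pi)J .
\end{equation}
This operator and its adjoint fix $\Om$. Put $x_a=x_a(\frac{i\pi}2)$. Since $\<\Om,x_aJx_aJ\Om\>\ge0$, we have $\kappa>0$, and we absorb $\sqrt\kappa$ into $x_a$.

For analytic $C\in\F'$, the relation $\Delta^{\frac12}x_a^*\Om=Jx_aJ\Om$ gives
\[
 \sum_a\<\Delta^{\frac14}x_a^*\Om,C\Delta^{\frac14}x_a^*\Om\>=\sum_a\<\Om,\Delta^{\frac14}C\Delta^{-\frac14}x_aJx_aJ\Om\>=\<\Om,C\Om\>.
\]
So $\Psi_a^*B\Om=B\Delta^{\frac14}x_a^*\Om$, for $B\in\F'$, defines $\Psi_a\in\F$ with $\sum_a\Psi_a\Psi_a^*=1$ and $\Delta^{\frac14}\Psi_a\Om=x_a\Om$. The same argument for the $x_a^*$ shows that $\Delta^{\frac14}x_a\Om\in\F\Om$. Therefore $x_a(u)$ extends to a bounded analytic function on the whole strip, with value $\Psi_a$ at $0$. So does \eqref{eq:VZ}, and its value $V_Z$ at $0$ satisfies $V_ZA\Om=\sum_a\Psi_aA\Psi_a^*\Om$. The relations (b) follow from \eqref{eq:exch} when all arguments are shifted by $u$ near $\frac{i\pi}2$. They extend to $u=0$ by analyticity.

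For $Z=(iy,-iy)$ with $y$ small, we have shown that $t(u+iy)t(u-iy)$ extends analytically to $\SS$. This continues $t$ meromorphically across $\RR$. By reflection, $t$ is meromorphic in $\CC$ and $t(\bar\z)\overline{t(\z)}=1$. Hence $\prod_{\z\in Z}t(u+\z)$ is unimodular on $\RR$ for every line $Z$, and $V_Z$ is unitary.

The completely positive map $A\mapsto\sum_a\Psi_aA\Psi_a^*$ thus preserves $\|A\Om\|$ and the state, so it is multiplicative. Therefore the projection $q=\Psi_Z^*\Psi_Z$ commutes with $1\otimes\F$. Then (b) shows that $q$ commutes with the entries of the unitary $\LL_Z(\eta)$. By irreducibility $q=1\otimes q_0$, with $q_0$ central of degree zero. So $q=1$.
\end{proof}

\section{Computing the spectrum}\label{spectrum}
\subsection{Finite Blaschke products}
If $1/p$ is not an integer, put $\M=\M_0$. If $p=1/N$, let $\M$ be generated by the elements of $\F$ of degrees $m\,(N+1,0;1)$, $m\in\ZZ$. We call $m$ the {\bf charge} and denote the corresponding operator by $Q$. Let $\H=\overline{\M\Om}$ and $\H_0=\overline{\M_0\Om}$. From now on commutants are taken on $\H$.

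The {\bf types} of particles are the breathers $k$, with $1\le k<1/p$, and the soliton $\sol$. To them we associate
\[
 T_k(\eta)=1/f_k(\eta),\qquad T_\sol(\eta)=\tanh\tfrac12(\eta-\tfrac{i\pi}2),\qquad m_\sol=M,
\]
and the masses $m_k$ of \eqref{eq:pred}. A {\bf configuration} is a finite product $t(\eta)=\prod_jT_{a_j}(\eta-\th_j)$ with real rapidities $\th_j$. The $a_j$ and $\th_j$ can be read off from the zeros of $t$.

\begin{proposition}\label{pr:spectrum}
There is a constant $\lambda$ such that the joint spectral measure of $\lambda^{-Q}V(\cdot)$ on $\H$ is carried by configurations. On $\H_0$ the number of solitons is even. The spectral subspace of $t=1$ is $\CC\Om$.
\end{proposition}
\begin{proof}
Suppose that $t$ vanishes at $\th+iy_0$, with $0<y_0<\frac\pi2$ and $y_0\notin\frac\g2\ZZ$. For this $\th$ take the smallest such $y_0$. Let $k=\lceil2y_0/\g\rceil$. Choose the line $Z_{k,y}$ whose highest point is $i(y_0+\delta)$, with $\delta>0$ small, and put $u=\th+i\delta$.

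In $\prod_\z t(u+\z)$ the lowest point contributes the pole of $t$ at $\th-iy_0$. The other points of the lower string have heights $-y_0+j\g\in(-y_0,y_0)\setminus\frac\g2\ZZ$, so they contribute no zero by minimality. The upper string contributes no zero for generic $\delta$. This contradicts Proposition \ref{pr:line}(a). So the zeros of $t$ in $\SS$ lie at the heights $\frac{k\g}2$, $\frac\pi2$ and $\pi-\frac{k\g}2$, symmetrically about the middle line.

By \eqref{eq:exch}, as $\eta\to\pm\infty$ we have
\[
 \rho_\eta(\Phi_i(\eta'))=r(\pm\infty)\,\Phi_i(\eta')\,d_i,\qquad d_i=(e_{ii}+e^{\mp i\nu\g}e_{\bar i\bar i})_\eta,
\]
up to an exponentially small error. Also $\rho_\eta(g)=g\sigma^z_\eta$. The matrices $d_i$ commute with $\rho_\eta(\F)$, and $d_+^{N+1}=\sigma^z_\eta$ if $p=1/N$. Let $x\in\M$ be a polynomial of charge $m$ in $g$ and the $\Phi_i(\eta')$, $\Phi_i(\eta')^*$. It follows that $\|\rho_\eta(x)-\lambda_\pm^mx\|$ decays exponentially, where $\lambda_\pm=r(\pm\infty)^{N+1}$. (If $\M=\M_0$, only $m=0$ occurs.)

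So $t-\lambda_\pm^m$ is square integrable on $\RR_\pm$ for almost every $t$ in this sector. Being bounded and analytic, $t$ then tends to $\lambda^m_\pm$ uniformly in closed substrips. Hence it has finitely many zeros and no singular factor at infinity. This gives the first two claims, with $\lambda=\lambda_+$.

Suppose that $t=1$ occurs at charge $m$. By the mean ergodic theorem, the corresponding subspace is spanned by vectors $x\Om$, where $x\in\M$ has charge $m$ and $\rho_\eta(x)=\lambda^mx$ for all $\eta$. Such an $x$ commutes with $\N$, so it is a multiple of a unitary, and a scalar if $m=0$. If $m\ne0$, then $x^2z^{-m(N+1)}$ is a central element of $\N$ which is not neutral. By Proposition \ref{pr:modular}, $x=0$.
\end{proof}

From now on $V(\eta)$ denotes the normalized operator $\lambda^{-Q}V(\eta)$ on $\H$. Then $V_Z$ is the function $\prod_{\z\in Z}t(\z)$ times a factor $e^{i\phi Q}$.

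\begin{lemma}\label{lm:rigid}
Let $\varphi$ be bounded and analytic in $\RR+i(0,h)$, where $\frac\pi2<h<\pi$. Assume that it is bounded below outside every neighborhood of one point of $i(0,\frac\pi2]$. Let $t_n$ be configurations with $\|t_n-\varphi\|_{L^2(\RR)}\to0$. Then $\varphi$ is a configuration with all rapidities zero. For large $n$, $t_n$ has the same particles, and their rapidities tend to zero. In particular, $\inf_{t\ne1}\|t-1\|_{L^2(\RR)}>0$.
\end{lemma}
\begin{proof}
The function $\log|t_n-\varphi|$ is subharmonic and bounded above. By the Poisson formula and Jensen's inequality, $t_n-\varphi\to0$ uniformly in closed substrips. Now apply Rouch\'e's theorem in $\frac\g4\le\im\z\le\frac12(\frac\pi2+h)$.
\end{proof}

\subsection{Translations and strict locality}
Define the energy and momentum as the functions $H\pm P=\sum_jm_{a_j}e^{\pm\th_j}$ of the configuration. Put $U(x)=e^{i(x_0H-x_1P)}$, and let the boosts be $e^{i\th K}$. These shift all rapidities by $\th$. We obtain a positive energy representation with a unique vacuum and a mass gap.

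For each configuration,
\[
 t(\eta)^2=1\mp\tfrac{4i}Me^{\mp\eta}(H\pm P)+O(e^{-2|\eta|})\qquad(\eta\to\pm\infty).
\]
So every $U(x)$ with $x\in\overline{W_R}$ is a strong limit of products of the $V(\eta)$. Hence $(\M,U,\Om)$ on $\H$ and $(\M_0,U,\Om)$ on $\H_0$ are Borchers triples.

\begin{proposition}\label{pr:local}
The triple $(\M_0,U,\Om)$ defines a Haag--Kastler net on $\H_0$.
\end{proposition}
\begin{proof}
We work on $\H_0$. Let $\beta_s=\Ad U(s,s)$ and $\mathcal R_s=\M_0\cap\beta_s(\M_0)'$ for $s>0$. Every double cone algebra contains a translate of some $\mathcal R_s$.

First we show that $\bigvee_s\beta_{-s}(\M_0)$ is the algebra of all bounded operators. For $C$ in its commutant and $A\in\M_0$, we have $\<A^*\Om,U(s,s)C\Om\>=\<C^*\Om,U(-s,-s)A\Om\>$ for all real $s$. This function is bounded and entire, hence constant. So $C\Om\in\CC\Om$ and $C$ is a scalar.

Let $B=a_Y$ be neutral, with $Y=(\eta_1,\dots,\eta_n)$. The isometry $w=z^{-n}\prod_j\Phi_+(\eta_j)\Phi_-(\eta_j)\in\M_0$ satisfies $wA=\rho_Y^2(A)w$ for $A\in\M_0$. As $B$ commutes with $\rho_Y(\M_0)$, it follows that
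\[
 B_s=\beta_s(w)^*B\beta_s(w)\in\mathcal R_s .
\]

We claim that $B_s\Om\to B\Om$. Given $\delta>0$, the Kaplansky density theorem provides $s_0$ and a contraction $w'\in\M_0$ with $\|V_Y^*w\Om-\beta_{-s_0}(w')\Om\|<\delta$. For $s\ge s_0$, the operator $D=\beta_s(w)-\rho_Y\beta_{s-s_0}(w')\in\M_0$ satisfies $\|D\|\le2$ and $\|D\Om\|<\delta$. Hence, for any $B'\in\M_0'$,
\[
 \|(B_s-B)\Om\|\le\|[B,D]\Om\|\le(\|B\|+\|B'\|)\delta+2\|(B-B')\Om\|.
\]
Choosing first $B'$ and then $\delta$ proves the claim. So $\bigcup_s\mathcal R_s$ is dense in $\M_0$.

Finally, let $\psi\perp\mathcal R_s\Om$ and $A\in\mathcal R_{s'}$. The function $\<\psi,\alpha_\th(A)\Om\>$ is analytic in $\SS$. It vanishes on a real half-line, because $\alpha_\th(\mathcal R_{s'})=\mathcal R_{e^\th s'}$. So it vanishes identically, and $\psi=0$.
\end{proof}

\section{Creating particles}\label{creating}
\subsection{Degenerating lines}
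Fix a type $a$. It is either a breather $k$, or, if $p=1/N$, the soliton, in which case we put $k=N$. We study the line $Z_\e=Z_{k,\frac\g2-\e}$ as $\e\searrow0$, and write $V_\e=V_{Z_\e}$.

At $\e=0$ its composition factors are given by (F2). For $k=N$ we have $[N+1]=0$ and $[N+1-m]=[m]$. So $\sL_{N+1}$ splits further, into $\sL_{N-1}$ and two one-dimensional modules $\pm\sh(\eta+i\g\frac{N+2}2)\sigma^z$ of spins $\pm\frac{N+1}2$.

We label the factors $X^c$ by {\bf channels} $c$. Each has the matrix $\varphi_c\LL^c$, where $\varphi_c$ is a scalar function and $\LL^c$ is the matrix for exchanging $\Phi(\eta)$ with a known unitary $\Psi^c$. Put $r_l(\eta)=\prod_{\z\in\Sigma_l}r(\eta-\z)$. Using $r(\eta+\frac{i\pi}2)r(\eta-\frac{i\pi}2)=\sb(\frac{i\pi}2-\eta)$, one obtains the following table.
\[
\begin{array}{c|c|c|c|c}
 \text{type}&c&\Psi^c&\varphi_c(\eta)&Q_c\\ \hline
 k&\emptyset&\Psi_{\Sigma_{k+1}}\Psi_{\Sigma_{k-1}}&1&0\\
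 &k&1&\frac{\sh(\eta-ik\g/2)}{\sh(\eta+ik\g/2)}\,r_{k+1}r_{k-1}&0\\[1mm] \hline
 \sol&\emptyset&\Psi_{\Sigma_{N-1}}\Psi_{\Sigma_{N-1}}&1&0\\
 &\pm&g\Psi_{\Sigma_{N-1}}&\mp\frac{\sh(\eta-i\pi/2)}{\sh(\eta+i\pi/2)}\,r_{N-1}&\pm1\\
 &*&1&-\varphi_+^2&0
\end{array}
\]
The charges $Q_c$ will be explained below. By Lemma \ref{lm:irr} the $X^c$ are irreducible, and they are pairwise inequivalent. We call $k$ and $\pm$ the {\bf species}.

\begin{lemma}\label{lm:degen}
There are unitary identifications of $X_{Z_\e}$ with $\bigoplus_cX^c$, preserving the spin, such that
\[
 \LL_{Z_\e}(\eta)=\bigoplus_c\varphi_c(\eta)\LL^c(\eta)+\sqrt\e\,\KK(\eta)+O(\e).
\]
Here $\KK$ has no diagonal blocks and no blocks between $\emptyset$ and $*$. Both $\KK$ and the remainder decay exponentially in $|\eta|$. If $\Psi_{\Sigma_l}$ is a factor of $\Psi^\emptyset$, the matrix which exchanges it with $\Psi_{Z_\e}$ has an expansion of the same form. The $\emptyset$-block of its leading term is the matrix which exchanges $\Psi_{\Sigma_l}$ with $\Psi^\emptyset$.
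\end{lemma}
\begin{proof}
In the fixed basis of $W_k\otimes W_k$, the matrix of the module is analytic in $\e$. So is the invariant form, after multiplication by a power of $\e$. Diagonalize the form analytically in each spin space (Rellich's theorem). Its eigenvalues vanish to some orders $n_i$.

In the resulting orthonormal basis, the $(i,j)$ entry of the matrix is $\e^{(n_i-n_j)/2}$ times an analytic function. By unitarity it is bounded. So the matrix is a power series in $\sqrt\e$, whose constant term commutes with the parity $(-1)^{n_i}$ and whose linear term anticommutes with it. The constant term is a unitary module, so it is completely reducible. It has the same traces as the module at $\e=0$, so it is $\bigoplus_cX^c$. The parity is a scalar on each $X^c$, and hence $\KK$ has no diagonal blocks. The limits of $\LL_{Z_\e}$ at $\pm\infty$ do not depend on $\e$, which gives the decay.

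Next let $k=N$, and remove all scalar factors so that the matrix is a Laurent polynomial in $e^{\nu\eta}$. By \eqref{eq:RTT}, the block of $\KK$ from $X^*$ to $X^\emptyset$ defines an extension of $X^*$ by $X^\emptyset$. We show that it splits.

Put $\eta_0=\frac{i\pi}2$. On $X^\emptyset$ the operator $\sA(\eta_0)$ is triangular with eigenvalues $\sh(i\g j)\sh(i\g j')$, $1\le j,j'\le N$, so it is invertible. On $X^*$ we have $\sA(\eta)=-\sh^2(\eta-\eta_0)$. So the kernel of $\sA(\eta_0)$ in the extension is spanned by one vector $v$, and $\sA(\eta)v=-\sh^2(\eta-\eta_0)v$. The relation
\[
 \sh(\eta_0-\eta)\sA(\eta_0)\sC(\eta)=\sh(\eta_0-\eta+i\g)\sC(\eta)\sA(\eta_0)-\sh(i\g)\sC(\eta_0)\sA(\eta)
\]
shows that $\sA(\eta_0)\sC(\eta)v$ is a constant multiple of $\sh(\eta-\eta_0)\sC(\eta_0)v$. Since $\sC(\eta)v\in X^\emptyset$, we get $\sC(\eta_0)v=0$, and then $\sC(\eta)v=0$. In the same way $\sB(\eta)v=0$. The commutator $[\sA(\eta_0),\sD(\eta)]$ is a combination of products $\sC\sB$, so $\sD(\eta)v\in\CC v$. Thus the extension splits. A rotation of size $O(\sqrt\e)$ removes this block of $\KK$, and the opposite block then vanishes by unitarity.

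For $\alpha_\eta(\Psi_{\Sigma_l})$ with $\eta\ne0$, the last claims follow from Proposition \ref{pr:line}(b). The exchange matrix is a product of factors $r$ and of the intertwiners for $W_l(\eta)\otimes W_k(\pm i(\frac\g2-\e))$, normalized on the vector of highest spin. All of these are holomorphic near $(\eta,\e)=(0,0)$. For the factors $r$, this is because their arguments stay in $|\im\th|<\pi$. For an intertwiner, the leading coefficient at a pole would be a nonzero intertwiner with a kernel, whereas the modules are irreducible by Lemma \ref{lm:irr}. By Cauchy's formula in $\eta$, the expansion extends to $\eta=0$. The exchange relation extends by continuity.
\end{proof}

Define
\[
 u_c=\Psi_{Z_\e}|_{X^c}\,(\Psi^c)^*z^{j_c},
\]
where $j_c$ is chosen so that $u_c\in\M$. Its charge is then $Q_c$. The $u_c$ depend on $\e$. They are isometries with $\sum_cu_cu_c^*=1$, and
\begin{equation}\label{eq:inter}
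 u_c\,V_cAV_c^*=V_\e AV_\e^*\,u_c\qquad(A\in\M).
\end{equation}
Here $V_c$ is the product of the $V_{\Sigma_l}$ for the strings in $\Psi^c$, times $(-1)^{j_cQ}$.

By Lemma \ref{lm:degen}, the unitary row $\mathbf u=(u_c)$ satisfies
\begin{equation}\label{eq:M}
 \mathbf u^*V(\eta)=\big(\operatorname{diag}(\varphi_c(\eta))+\sqrt\e\,M_1(\eta)+O(\e)\big)V(\eta)\mathbf u^*,
\end{equation}
where we have absorbed the constants $\lambda^{-Q_c}$ into $\varphi_c$. The matrix $M_1$ has entries in $\M$ and is independent of $\e$. It has the vanishing blocks and the decay of $\KK$. A relation of the same form holds with $V(\eta)$ replaced by a factor $V_{\Sigma_l}$ of $V_\emptyset$. Its leading term is diagonal with $\emptyset$-entry $1$.

From \eqref{eq:M} we get $\int\|(V(\eta)-\varphi_c(\eta))u_c\Om\|^2d\eta\to0$. By Lemma \ref{lm:rigid}, for a species $c$ we therefore have $\varphi_c=T_a$, and $\varphi_*=T_\sol^2$. Moreover, the spectral measure of $u_c\Om$ concentrates on a single particle of type $a$ with rapidity near $0$. The Poisson formula and the Stone--Weierstrass theorem also give
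\begin{equation}\label{eq:weak}
 \|F(t)\,u_c-u_c\,F(T_at)\|\to0\qquad\text{for species $c$ and }F\in C(\mathcal S).
\end{equation}

The next proposition is the key to completeness.

\begin{proposition}\label{pr:key}
There is a sequence $\e\to0$ with the following property. Let $\psi=A\Om=A'\Om$ with $A\in\M$ and $A'\in\M'$. Then there are vectors $\chi_c$, independent of $\e$, such that
\[
 \Xi_\e:=\e^{-\frac12}(V_\e-V_\emptyset)\psi=\sum_{c\text{ \rm a species}}u_c\chi_c+o(1).
\]
Moreover, $\|\Xi_\e\|\le C(\|A\|+\|A'\|)$.
\end{proposition}
\begin{proof}
Put $w_c=u_c^*\Om$. By \eqref{eq:M},
\[
 (1-\varphi_c(\eta)V(\eta))w_c=\sqrt\e\sum_{c'}M_1(\eta)_{cc'}V(\eta)w_{c'}+O(\e)\qquad\text{in }L^2(d\eta;\H).
\]
By Lemma \ref{lm:rigid}, $\int|1-\varphi_cV|^2d\eta$ is bounded below, except on $\CC\Om$ when $c=\emptyset$. Hence $w_c=O(\sqrt\e)$ for $c\ne\emptyset$. Inserting this into the equation again gives $w_\emptyset=\omega_\e\Om+O(\e)$, with $|\omega_\e|=1+O(\e)$.

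Take a sequence along which the phase of $\omega_\e$ converges, and absorb this phase into $u_\emptyset$. This only weakens the remainders to $o(\sqrt\e)$. The same equation now shows that $w_*=o(\sqrt\e)$, and that $w_c/\sqrt\e$ converges for each species $c$.

Call a vector $\phi$ good if $u_\emptyset^*\phi=\phi+o(\sqrt\e)$, $u_*^*\phi=o(\sqrt\e)$, and $u_c^*\phi/\sqrt\e$ converges for each species. We have shown that $\Om$ is good. So is $\psi=A'\Om$, as $A'$ commutes with the $u_c^*$. The relation \eqref{eq:M} for $V_{\Sigma_l}$ shows that $V_{\Sigma_l}$ preserves good vectors, and so does $(-1)^Q$. Hence $V_\emptyset\psi$ is good.

Now we compare two expansions. By \eqref{eq:inter} and $\sum_cu_cu_c^*=1$,
\begin{align*}
 V_\e\psi&=\sum_cu_cV_cAV_c^*w_c=u_\emptyset V_\emptyset\psi+\sum_{\text{species}}u_cV_cAV_c^*w_c+o(\sqrt\e),\\
 V_\emptyset\psi&=\sum_cu_cu_c^*V_\emptyset\psi=u_\emptyset V_\emptyset\psi+\sum_{\text{species}}u_cu_c^*V_\emptyset\psi+o(\sqrt\e).
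\end{align*}
Subtracting gives the expansion, and all bounds are linear in $\|A\|$ and $\|A'\|$.
\end{proof}

\subsection{One-particle spaces}
The vector $\Xi_\e$ can also be computed from the spectral decomposition. The points of $Z_\e$ are $\pm i(\frac{k\g}2-\e)$ and $\z\pm i\e$, $\z\in\Sigma_{k-1}$. In $\prod_\z t(\z)$, the zeros and poles close to the second kind of points cancel in conjugate pairs. The two extreme points see only particles of type $a$. Hence $V_\e V_\emptyset^*$ is a product over the particles of the configuration, with the factors
\begin{equation}\label{eq:narrow}
 (1+O(\e))\,\frac{\th_j+i\e}{\th_j-i\e}\quad\text{for type }a,\qquad 1+O(\e)\quad\text{otherwise}.
\end{equation}
There is no further factor $e^{i\phi Q}$, because $V_\e\to V_\emptyset$ strongly by Proposition \ref{pr:key}.

Let $\Pi_a$ be the spectral projection of the configurations which consist of one particle of type $a$.

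\begin{proposition}\label{pr:one}
$\Pi_a\H$ is the direct sum, over the species $c$ of type $a$, of one copy $\H^{(c)}$ of $L^2(\RR,d\th)$. It has charge $Q_c$, and it carries the irreducible representation of mass $m_a$.
\end{proposition}
\begin{proof}
As boosts shift the rapidity, the part of $\Pi_a\H$ with charge $m$ is $L^2(\RR;\mathcal K_m)$ for some Hilbert space $\mathcal K_m$. Considering $u_c\Om$ shows that $\mathcal K_{Q_c}\ne0$.

Let $\psi=A\Om$, with $A$ analytic of charge $m$. Its component $\psi_a(\th)$ is continuous, and the values $\psi_a(0)$ are dense in $\mathcal K_m$. By \eqref{eq:narrow}, $\Pi_a\Xi_\e=f_\e\otimes\psi_a(0)+o(1)$, where the scalar function $f_\e$ does not depend on $\psi$ and $\|f_\e\|^2\to4\pi$.

On the other hand, $\Pi_au_c\chi\to0$ for $\chi\perp\Om$, by \eqref{eq:weak}. Indeed, the closure in $\mathcal S$ of the one-particle configurations contains only these and constants. So Proposition \ref{pr:key} gives $\Pi_a\Xi_\e=\sum_c\<\Om,\chi_c\>u_c\Om+o(1)$. Hence $\dim\mathcal K_m$ is at most the number of species of type $a$ with $Q_c=m$.
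\end{proof}

\section{Scattering}\label{scattering}
\subsection{Scattering states}
Most breather masses are embedded in the continuum, so we use the $V(\eta)$ to isolate them. Let $\xi\in\H^{(c)}$ have rapidities in a compact interval $I$. A {\bf right creator} for $\xi$ is a polynomially bounded family $B_\tau$, $\tau\in\RR$, with $B_\tau\Om=\xi$ and the following property. For every $\delta>0$, $B_\tau$ is within $O(|\tau|^{-\infty})$ in norm of the algebra of the wedge
\[
 W_R+\big(\tau,\ \min_{\th\in I}\tau\tanh\th-\delta|\tau|\big).
\]
Left creators $B'_\tau$ are defined by reflection. For an isolated mass shell, the usual Haag--Ruelle operators of the net are right creators.

\begin{lemma}\label{lm:creator}
Let $I$ be sufficiently short, $h\in C_c^\infty(I)$, and let $A\in\M$ have charge $Q_c$. Then $\xi=h(\th)\Pi_aA\Om$ has a right creator, with bounds which depend on $A$ only through $\|A\|$. Two such creators with the same $c$ and $I$ satisfy $B_\tau^*\tilde B_\tau\Om=\<\xi,\tilde\xi\>\Om$. Elements of $\M'$ give left creators in the same way.
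\end{lemma}
\begin{proof}
Take a ball $O$ in momentum space, of diameter less than the mass gap, which contains the part of the shell over $I$. The configurations with momentum in $\overline O$ have boundedly many particles with bounded rapidities, so they form a compact set. Those consisting of a single $a$ form an open and closed subset, and finitely many values $t(\eta_1),\dots,t(\eta_n)$ separate them from the others.

Choose $\chi\in C_c^\infty(O\times\mathbb T^n)$ which equals $1$ on single $a$ with rapidity in $I$, and vanishes on all configurations other than a single $a$. Smear $\Ad(U(x)\prod_jV(\eta_j)^{l_j})A$ with the Fourier transform of $\chi$, and call the result $B$. Put $Y=(\eta_1,\dots,\eta_n)$, $L=\lfloor|\tau|^{\frac12}\rfloor$ and
\[
 B_\tau=\int dx\,f_\tau(x)\Ad\big(U(\tau,x)V_Y^L\big)B,
\]
where $f_\tau$ is determined by
\[
 \int dx\,f_\tau(x)e^{-ixm_a\sinh\th}=h(\th)e^{-i\tau m_a\cosh\th}\prod_jT_a(\eta_j-\th)^{-L}.
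\]
Then $B_\tau\Om=\xi$. Up to $O(|\tau|^{-\infty})$, only $|x|,|l_j|\le L$ contribute to $B$, so that only positive powers of the $V(\eta_j)$ act on $A$. By non-stationary phase, $f_\tau$ is rapidly decreasing outside the $\delta|\tau|$-neighborhood of $\tau\tanh I$. This gives the localization.

The energy-momentum transfer of $B_\tau^*\tilde B_\tau$ lies in $O-O$, which meets the spectrum only at $0$. This gives the formula for $B_\tau^*\tilde B_\tau\Om$. For left creators, use $-L$.
\end{proof}

Call $\xi$ regular if it is as in Lemma \ref{lm:creator} with $A$ analytic. Regular vectors are total, and they have creators of both kinds. Take regular $\xi_1,\dots,\xi_n$ with intervals $I_1>\dots>I_n$. For $\tau\to+\infty$, $B_{j,\tau}$ commutes with $B'_{l,\tau}$ and its adjoint up to $O(\tau^{-\infty})$ when $j<l$. Hence, as in \cite{Duell18},
\[
 B_{1,\tau}\cdots B_{n,\tau}\Om=B'_{n,\tau}\cdots B'_{j+1,\tau}B_{1,\tau}\cdots B_{j,\tau}\Om+O(\tau^{-\infty}).
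\]
So the left-hand side changes only by $O(\tau^{-\infty})$ if $B_{j,\tau}$ is replaced by another right creator, or by $B_{j,\tau'}$ with $|\tau-\tau'|\le1$. It therefore converges, and the limit depends only on the $\xi_j$. This is the outgoing state. The incoming state is $\lim_{\tau\to-\infty}B_{n,\tau}\cdots B_{1,\tau}\Om=\lim_{\tau\to-\infty}B'_{1,\tau}\cdots B'_{n,\tau}\Om$.

Conjugating the creators by $V(\eta)$ shows that $V(\eta)$ acts on these states as $\prod_jT_{a_j}(\eta-\th_j)$. The displayed formula with $j=1$, together with Lemma \ref{lm:creator}, shows that inner products factorize. We obtain isometries
\[
 \sW^{\tout},\sW^{\tin}:\ \bigoplus_{n\ge0}\ \bigoplus_{c_1,\dots,c_n}L^2(\th_1>\dots>\th_n)\longrightarrow\H,
\]
which intertwine the spectral measures and the charge. In these arguments $\xi_1$ needs only a right creator for the outgoing state, and only a left creator for the incoming state.

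For a species $c$ put $u'_c=V_\e^*u_cV_c$. It belongs to $\M'$ by \eqref{eq:inter}. Let $\xi_\e=h(\th)\Pi_au_c\Om$, where $h=1$ near $0$ and $h$ has small support. Then $\xi_\e-u_c\Om\to0$.

\begin{lemma}\label{lm:add}
If all rapidities in $\phi$ are negative, then as $\e\to0$,
\[
 u_c\sW^\tout\phi-\sW^\tout(\xi_\e\otimes\phi)\to0,\qquad u'_c\sW^\tin\phi-\sW^\tin(V_\e^*\xi_\e\otimes\phi)\to0.
\]
If all are positive, the same holds with $\tin$ and $\tout$ interchanged and the new particle placed last.
\end{lemma}
\begin{proof}
We prove the first relation, the others being its mirror images. By density, let $\phi$ be a product of regular vectors, and shrink the support of $h$ so that it lies above their rapidities. Let $C'_\tau$ be the product of their left creators, so that $C'_\tau\Om\to\sW^\tout\phi$. As $\|u_c\|=1$, we have $\sW^\tout(\xi_\e\otimes\phi)=C'_\tau\xi_\e+O(\tau^{-\infty})$ uniformly in $\e$.

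Fix a large $\tau$. Up to $O(\tau^{-\infty})$, $C'_\tau$ equals some $C'\in U(x)\M'U(x)^*$ with $x\in W_R$. The operator $u^x=e^{-im_ax_0}U(x)u_cU(x)^*\in\M$ commutes with $C'$. Since $u_c\Om$ concentrates at rapidity zero, $(u^x-u_c)\Om\to0$. Hence $u^x-u_c\to0$ strongly, and $C'\xi_\e=u^xC'\Om+o(1)=u_cC'\Om+o(1)$. Now let $\tau\to\infty$.
\end{proof}

\subsection{Completeness}
Call a configuration admissible if $p=1/N$, or if it contains no soliton.

\begin{proposition}\label{pr:complete}
The range of $\sW^\tout$ is the spectral subspace of the admissible configurations.
\end{proposition}
\begin{proof}
Let $\Theta$ be the projection onto the complement of the range. It commutes with the spectral measure. We show by induction on $n$ that $\Theta$ vanishes on admissible configurations with $n$ particles. The case $n=0$ is in Proposition \ref{pr:spectrum}.

We first note that, for fixed $\th$, the set of configurations containing the rapidity $\th$ is null. Indeed, a finite measure charges at most countably many of these sets, $\H$ is separable, and boosts permute them.

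Fix a type $a$ and $\psi=A\Om$ with $A$ analytic. Apply Proposition \ref{pr:key} to $\alpha_{-\th}(A)$, and boost back. We obtain vectors
\[
 \Xi_\e(\th)=\sum_c\alpha_\th(u_c)\chi_c(\th)+o(1),
\]
bounded uniformly in $\e$ and $\th$. Let $\chi'_c(\th)$ be the part of $\chi_c(\th)$ on admissible configurations with $n-1$ particles, all with rapidities $\le\th$. Let $\chi''_c(\th)$ be the rest. By the induction hypothesis and the remark above, $\chi'_c(\th)$ is an outgoing state with rapidities $<\th$. So $\Theta\alpha_\th(u_c)\chi'_c(\th)\to0$ by Lemma \ref{lm:add}.

Let $F\in C_c(\RR\times\mathcal S)$. By \eqref{eq:weak} and bounded convergence,
\[
 \limsup_{\e\to0}\int d\th\,\|F(\th,t)\Theta\,\Xi_\e(\th)\|^2\le\sum_c\int d\th\,\|F(\th,T_a(\cdot-\th)t)\chi''_c(\th)\|^2 .
\]
We bound the left-hand side from below with \eqref{eq:narrow} and Fatou's lemma. Near a rapidity $\th_j$ of type $a$ and multiplicity $m$, substitute $x=(\th-\th_j)/\e$ and use $\int|(\frac{x-i}{x+i})^m-1|^2dx=4\pi m$. The left-hand side is then at least
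\[
 4\pi\int d\mu_{\Theta\psi}(t)\sum_{j:\,a_j=a}|F(\th_j,t)|^2,
\]
where $\mu_{\Theta\psi}$ is the spectral measure of $\Theta\psi$.

As $F$ is arbitrary, this is an inequality between two measures on $\RR\times\mathcal S$. By the definition of $\chi_c''$, the larger one vanishes on the set of pairs $(\th,t)$ such that $t$ is admissible and has $n$ particles, all with rapidities $\le\th$. Hence $\mu_{\Theta\psi}$ vanishes on the admissible $n$-particle configurations in which a fastest particle has type $a$. As $a$ is arbitrary and the vectors $\psi$ are dense, the induction is complete.
\end{proof}

\subsection{The S-matrix}
Put $Z^k=\Sigma_{k+1}\cup\Sigma_{k-1}$ and $Z^\pm=\Sigma_{N+1}$. For species $c,c'$, where $c'$ has type $a'$, let
\[
 S^0_{cc'}(\th)=\prod_{\z\in Z^c}T_{a'}(\th+\z)^{-1}.
\]

\begin{proposition}\label{pr:S}
We have $\sW^\tin=\sW^\tout\mathsf S$, where $\mathsf S$ is multiplication by $\prod_{j<l}S_{c_jc_l}(\th_j-\th_l)$. Here $S_{cc'}=\varkappa^{Q_cQ_{c'}}S^0_{cc'}$, with a constant $\varkappa$ of modulus one.
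\end{proposition}
\begin{proof}
The operator $\mathsf S=\sW^{\tout*}\sW^\tin$ commutes with the spectral measure, so it is decomposable with respect to the rapidities. Assume by induction that on $n-1$ particles it is a unitary multiplication operator, so that $\sW^\tin\phi=\sW^\tout\mathsf S\phi$ there. Let $\phi$ have $n-1$ particles, with negative rapidities.

The operators $V_\e$ and $V_c$ are multiplicative in the particles, and $u_c=V_\e u'_cV_c^*$. So the two relations of Lemma \ref{lm:add} give
\[
 \sW^\tout(\xi_\e\otimes\mathsf S\phi)=u_c\sW^\tin\phi+o(1)=\sW^\tin(\xi_\e\otimes V_\e V_c^*\phi)+o(1).
\]
On $\phi$, the operator $V_\e V_c^*$ converges to $\prod_le^{i\phi_cQ_{c_l}}S^0_{cc_l}(-\th_l)^{-1}$, with a constant $\phi_c$. The functions $|\xi_\e|^2$ form an approximate identity. Applying the argument at every rapidity, we obtain the product formula on $n$ particles, with $S_{cc'}=e^{-i\phi_cQ_{c'}}S^0_{cc'}$.

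It remains to fix the phases. For two particles, we can also create the slower one with $u_{c'}$, by the second part of Lemma \ref{lm:add}. This gives
\[
 S_{cc'}(\th)=e^{i\phi_{c'}Q_c}\prod_{\z\in Z^{c'}}T_a(\z-\th),
\]
where $a$ is the type of $c$. If $c$ is a breather, both this product and $S^0_{cc'}$ tend to $1$ as $\th\to\infty$, so $e^{i\phi_cQ_{c'}}=1$. For solitons, the first expression gives $S_{c+}S_{c-}=(S^0_{++})^2$. The second gives $S_{+c}S_{-c}=(S^0_{++})^2$, since $T_\sol(-\th)=-T_\sol(\th)^{-1}$. These relations leave the single constant $\varkappa$.
\end{proof}

\section{Summary: the model and its particles}\label{summary}
The identity $f_l(\th+\frac{ij\g}2)f_l(\th-\frac{ij\g}2)=f_{l+j}(\th)f_{l-j}(\th)$ shows that $S^0_{kl}$ is the amplitude in \eqref{eq:pred}. The soliton amplitudes are read off from the definition of $S^0$. Since $\mathsf S$ is unitary, $\sW^\tin$ and $\sW^\tout$ have the same range. Collecting Propositions \ref{pr:spectrum}, \ref{pr:local}, \ref{pr:one}, \ref{pr:complete} and \ref{pr:S}, we have proved the following.

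\begin{theorem}\label{th:main}
Let $0<p<1$ and $M>0$. There is a Haag--Kastler net on a Hilbert space $\H_0$, with a unique vacuum and a mass gap, whose wedge modular group is the boost group, and which has the following properties.
\begin{enumerate}
 \item[(1)] The space $\H_0$ decomposes over finite configurations of breathers, of masses $m_k=2M\sin\frac{k\pi p}2$ with $1\le k<1/p$, and of an even number of solitons of mass $M$. Energy and momentum are the sums over the configuration. Each breather occurs with multiplicity one.
 \item[(2)] The incoming and the outgoing states of breathers each span the whole subspace without solitons. This subspace contains all states of mass less than $2M$. The S-matrix on it factorizes, with the amplitudes \eqref{eq:pred}.
 \item[(3)] If $p=1/N$ with $N\ge2$, the net is the charge zero part of a Borchers triple on $\H\supset\H_0$ which is asymptotically complete. Its particles are exactly the $N-1$ breathers, one soliton and one antisoliton, of charges $\pm1$. The S-matrix is diagonal and factorizes. The amplitudes which involve solitons are
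 \[
  S_{k\pm}(\th)=S_{\pm k}(\th)=\prod_{\z\in\Sigma_{k+1}\cup\Sigma_{k-1}}\coth\tfrac12\big(\th+\z-\tfrac{i\pi}2\big),
 \]
 \[
  S_{cc'}(\th)=\varkappa^{Q_cQ_{c'}}\prod_{j=1}^{N-1}\coth\tfrac12\big(\th-\tfrac{i\pi j}N\big)\qquad(c,c'=\pm),
 \]
 with a constant phase $\varkappa$. In particular, $\H_0$ is spanned by the incoming, and by the outgoing, scattering states of total charge zero.
\end{enumerate}
\end{theorem}

The phase $\varkappa$ reflects the statistics of the soliton operators. On $\H_0$ it contributes only the factor $\varkappa^{-n/2}$ for $n$ solitons and antisolitons, which can be absorbed into the phases of the outgoing states.

\section{Concluding remarks}
For $1/p\notin\ZZ$, the solitons are expected to scatter with reflection. The line $Z_{k,y}$ still degenerates when its highest point reaches $\frac{i\pi}2$. Yet the new composition factor is not a product of known lines and a one-dimensional module, so Section \ref{creating} does not apply. Completeness in the subspace with solitons remains open at these couplings.

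We have not shown that the extreme vacuum of Section \ref{vacuum} is unique; Theorem \ref{th:main} holds for every choice. It would also be interesting to compare $\M$ with the weakly wedge-local fields of \cite{CT15,CT17}. One expects suitable closures of the latter to be affiliated with it, and this would select their domains.

\appendix
\section{The Bethe vector}
We use the algebraic Bethe ansatz in the following form \cite{KBI93}. Let $v=e_+\otimes\dots\otimes e_+\in\E_Y$, and for distinct $\lambda_1,\dots,\lambda_n$ put
\[
 \Lambda^{(1)}(\z)=\prod_k\frac{\sh(\z-\lambda_k-i\g)}{\sh(\z-\lambda_k)},\qquad
 \mathfrak a(\z)=\prod_j\sb(\z-\eta_j)\prod_k\frac{\sh(\z-\lambda_k+i\g)}{\sh(\z-\lambda_k-i\g)}.
\]
If $\mathfrak a(\lambda_k)=-1$ for all $k$, then $\psi=\prod_k\sB(\lambda_k)v$ satisfies $\Tr_0\T_Y(\z)\psi=\Lambda^{(1)}(\z)(1+\mathfrak a(\z))\psi$. Suppose also that no two roots differ by $\pm i\g$ and that $\sb(\lambda_k-\eta_j)\ne0$. Then, by the Gaudin--Korepin formula, $\<v,\prod_k\sC(\lambda_k)\psi\>$ is a nonzero multiple of the Jacobian of the logarithmic Bethe equations. The convexity argument below is that of \cite{YY66}.

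\begin{lemma}\label{lm:bethe}
Let $Y=(\eta_1,\dots,\eta_{2n})$ be real. The operators $\Tr_0\T_Y(\z)$ have a common unit eigenvector whose eigenvalue $\Lambda(\z)$ has no zero in $0\le\im\z\le\frac\pi2$. It has nonzero limits as $\re\z\to\pm\infty$, and $|\Lambda(\th)|\ge1-|\sb(\th-\eta_1)|$ for real $\th$.
\end{lemma}
\begin{proof}
For $0<y<\frac{\pi+\g}2$ put $E_y(x)=\frac{\sh(iy+x)}{\sh(iy-x)}$. We have $|E_y|<1$ in $-\frac\pi2\le\im x<0$. On $\RR$, $E_y=e^{-i\vartheta_y}$, where $\vartheta_y(x)=2\arctan(\cot\nu y\tanh\nu x)$ is odd, has positive derivative, and tends to $\pi-2\nu y$. We use $y=\frac\pi2$ and $y=\g$, the latter being allowed since $p<1$.

Let $\lambda_k=x_k+\frac{i\pi}2$ with real $x_k$. Then
\[
 \mathfrak a(x+\tfrac{i\pi}2)=(-1)^n\prod_jE_{\pi/2}(x-\eta_j)\prod_kE_\g(x-x_k)=(-1)^ne^{-iZ(x)}.
\]
As $\pi(1-\nu)=\nu\g$, the function $Z(x)=\sum_j\vartheta_{\pi/2}(x-\eta_j)+\sum_k\vartheta_\g(x-x_k)$ increases from $-n\pi$ to $n\pi$.

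The equations $Z(x_k)=\pi(2k-n-1)$ describe the critical points of
\[
 \sum_{k,j}\int_0^{x_k-\eta_j}\vartheta_{\pi/2}+\sum_{k<l}\int_0^{x_k-x_l}\vartheta_\g-\pi\sum_{k<l}(x_l-x_k).
\]
This function has a positive definite Hessian. Up to a constant, it is at least
\[
 2n\nu\g\sum_k|x_k|-2\nu\g\sum_{k<l}|x_k-x_l|\ge2\nu\g\sum_k|x_k|.
\]
So it has a minimum. There the $x_k$ are distinct, the Bethe equations hold, and $\psi\ne0$.

On the middle line, the zeros of $1+\mathfrak a$ are simple and are exactly the $\lambda_k$. They cancel the poles of $\Lambda^{(1)}$. In $0\le\im\z<\frac\pi2$ we have $|\mathfrak a|<1$, and $\Lambda^{(1)}$ has no zero in the closed half-strip. At infinity, $\mathfrak a\to1$ and $\Lambda^{(1)}$ has unimodular limits. On $\RR$ we have $|\Lambda^{(1)}|=1$ and $|\mathfrak a(\th)|\le|\sb(\th-\eta_1)|$.
\end{proof}

\end{document}
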